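\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\bA{\mathbf A}\def\bC{\mathbf C}\def\bD{\mathbf D}\def\bG{\mathbf G}
\def\bH{\mathbf H}\def\bJ{\mathbf J}\def\bL{\mathbf L}\def\bM{\mathbf M}
\def\bP{\mathbf P}\def\bS{\mathbf S}\def\bT{\mathbf T}\def\bU{\mathbf U}
\def\bX{\mathbf X}
\def\fc{\mathfrak c}\def\fd{\mathfrak d}\def\ff{\mathfrak f}\def\fg{\mathfrak g}
\def\fh{\mathfrak h}\def\fj{\mathfrak j}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
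\def\fo{\mathfrak o}\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fs{\mathfrak s}
\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\def\cB{\mathcal B}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\bs{\backslash}
\def\eram{\epsilon^{\rm ram}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\leg}{leg}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Weil}{Weil}

\title{Distinguished Non-singular Supercuspidal Representations\\ and Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $p$ sufficiently large, we prove a multiplicity formula for regular, and more generally non-singular, supercuspidal representations of a reductive $p$-adic group with respect to an arbitrary spherical subgroup. The multiplicity is a signed count of orbits of an elliptic torus in finitely many fibers of a moment map. For symmetric subgroups and regular representations the formula reduces to Hakim's. It implies a bound on the multiplicities that is uniform in the representation and the field.
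\end{abstract}

\tableofcontents
\parskip=.08in

\section{Introduction}

Hakim \cite{Hak} computed the multiplicities of Kaletha's regular supercuspidal representations with respect to the fixed points of an involution. Here we compute them with respect to any spherical subgroup, and we allow a character of the subgroup as well as non-regular representations.

We prove (Theorem \ref{main}) that
$$\langle\Theta,\pi(\mu)\rangle_G^\chi=\sum_{\bS\in\mathscr S_\mu}\sgn(\bS)\sum_{\zeta\in T\bs\Theta_\bS}\langle\zeta,\mu\rangle_T^{\chi\varepsilon}.$$
Both sums are finite, and the symbols have the following meanings.
\begin{itemize}
\item $\bG$ is a connected reductive group over a finite extension $F$ of $\Q_p$, and $\bH$ is a spherical $F$-subgroup, not necessarily connected or reductive. We put $G=\bG(F)$, $H=\bH(F)$ and $\Theta=G/H$. The prime $p$ is large in the sense of Hypothesis \ref{hyp}.
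\item $\chi$ is a character of $H$ with $\chi(\exp N)=\psi(\lambda(N))$ for all topologically nilpotent $N\in\fh$. Here $\psi$ is a character of $F$, and $\lambda$ is the differential of an $F$-homomorphism $\bH\to\mathbb G_a$, possibly trivial. For $y=gH$, conjugation by $g$ defines $\bH_y$, $\chi_y$ and $\lambda_y$.
\item $(\bT,\mu)$ is a non-singular elliptic pair (Definition \ref{nonsing}), for example a tame elliptic regular pair, and $\pi(\mu)$ is the associated supercuspidal representation.
\item $\mathscr S_\mu$ is an explicit finite set of subtori of $\bT$. For each $\bS\in\mathscr S_\mu$ we choose a generic $Y_\bS\in\ft^*\subset\fg^*$ that vanishes on $\fs$ and represents $\mu|T_{0+}$ (see \S\ref{sec:special}).
\item $\Theta_\bS=\{y\in\Theta:\ \bS\subset\bH_y,\ Y_\bS|\fh_y=\lambda_y\}$.
\item $\sgn(\bS)=\pm1$, and $\varepsilon_\bS$ is a function on $T$ that restricts to a quadratic character of the stabilizer $T_y$ of each $y\in\Theta_\bS$. Both are defined in terms of roots in \S\ref{sec:signs}.
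\item $\langle\zeta,\mu\rangle_T^{\chi\varepsilon}$ is $1$ if $\mu|T_y=\chi_y\varepsilon_\bS$ for $y\in\zeta$, and is $0$ otherwise.
\item $\langle\Theta,\pi(\mu)\rangle_G^\chi=\dim\Hom_H(\pi(\mu),\chi)$.
\end{itemize}
Characters of arbitrary depth that factor through a torus are also covered (Remark \ref{twist}). The formula therefore applies to the Gan--Gross--Prasad, triple product, Bessel, Shalika and Ginzburg--Rallis models, and to twisted linear periods.

When $\bH=\bG^\theta$ is symmetric, the union of the sets $\Theta_\bS$ is described by the involutions that stabilize $\bT$. If $\mu$ is also regular, every nonzero term has sign $+1$, and we recover Hakim's formula (Corollary \ref{symm}). For other subgroups the sets $\Theta_\bS$ move with $Y_\bS$, and negative terms do occur (Example \ref{tunnell}). In all cases the multiplicity is bounded independently of $\mu$ and $F$ (Corollary \ref{bound}). For these representations and fields, this is the bound conjectured by Aizenbud and Avni \cite{AA}.

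The proof has three steps. The representation $\pi(\mu)$ is induced from a representation $\kappa$ of a compact-mod-center group $K$. The first step, as in \cite{Lus} and \cite{Hak}, is to average the character of $\kappa$ over each stabilizer $K_y$. The Jordan decomposition reduces this to integrals over topologically nilpotent elements.

In the symmetric case such integrals are evaluated with the help of the involution, by the theorems of Hakim--Murnaghan \cite{HM} and Lusztig \cite{Lus}. Our second step replaces those theorems. The same integrals occur when one averages the Fourier transform of a coadjoint $K$-orbit, and that average is a symplectic volume. M\"obius inversion over subtori of $\bT$ then expresses each integral in terms of volumes (Proposition \ref{mobius}).

The third step identifies each volume with a weighted number of $T$-orbits (Proposition \ref{count}). This is where sphericity is used. It involves no representation theory, so we present it first.

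The result has limits. Our condition on $p$ is stronger than that of \cite{Hak}, so we do not recover Hakim's theorem at small primes. If $\pi(\mu)$ is reducible, which does not happen for regular $\mu$, we compute its total multiplicity and not that of each constituent. We also do not treat the singular supercuspidal representations. For products of general linear groups the last two restrictions are vacuous, since there every supercuspidal representation is regular when $p$ is large.

Besides \cite{Hak}, the closest $p$-adic work is Zhang's criterion for distinction in the symmetric case \cite{Zha}. Liu and Nie \cite{LN} treat symmetric pairs over the rings $\mathbb F_q[t]/(t^{r+1})$. Over finite fields, Reeder \cite{Ree} studied restrictions of Deligne--Lusztig characters to reductive subgroups, and Shi \cite{Shi} obtained a signed formula for connected spherical subgroups. Shi also uses Fourier transforms and twisted cotangent bundles, and our theorem can be regarded as a $p$-adic counterpart of that formula for arbitrary depth and ramification. The expectation that multiplicities count orbits in fibers of a moment map comes from the orbit method; see \cite{DR2} for Whittaker models. The geometry in \S\ref{sec:moment} follows ideas of Knop \cite{Kno}.

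\section{Spherical varieties and moment maps}

\subsection{Notation and assumptions on $p$}\label{sec:notation}

Let $F/\Q_p$ have ramification index $e$, ring of integers $\fo$, maximal ideal $\fp=\varpi\fo$, and residue field $\ff$ of order $q=|\varpi|^{-1}$. The character $\psi$ is trivial on $\fp$ but not on $\fo$. Algebraic groups are written in boldface, their groups of $F$-points in italics, and their Lie algebras in Gothic letters. A subscript $y$ denotes a stabilizer. A superscript denotes fixed points on a set, and the connected centralizer in a reductive group.

For a lattice $\cL$, let $\cL^\bullet$ be the lattice of linear forms that map $\cL$ into $\fp$. Haar measures on a group and its Lie algebra are matched by $\exp$. Dual spaces carry dual measures, so that $\vol(\cL)\vol(\cL^\bullet)=1$. Symplectic spaces carry self-dual measures, and symplectic manifolds carry the resulting Liouville measures. The symbol $\oint$ denotes an average.

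Let $\bG,\bH,\chi,\lambda$ be as in the introduction, and let $\bT$ be an elliptic maximal $F$-torus of $\bG$. Note that $\lambda_y$ vanishes on the Lie algebra of every torus in $\bH_y$. We identify characters and cocharacters of $\bT$ with their differentials, and extend elements of $\ft^*$ by zero on the root spaces.

By Chevalley's theorem there is an $F$-representation $V$ of $\bG$ such that $\bG$ acts faithfully on $\mathbb P(V)$ and $\bX=\bG/\bH$ is the orbit of an $F$-point of $\mathbb P(V)$. Let $\Sigma\subset X^*(\bT)$ be the set of differences of weights of $V$. It contains the roots and generates $X^*(\bT)$. A {\bf $\Sigma$-subgroup} of $\bT$ is the common kernel of a subset of $\Sigma$. Every stabilizer $\bT_y$ with $y\in\bX$ is a $\Sigma$-subgroup. Let $\check\Sigma\subset X_*(\bT)$ consist of the coroots and of the generators of $X_*(\bD)$ for all one-dimensional $\Sigma$-subgroups $\bD$. Put $n=\max(\dim V,\dim\bG)$. We assume the following throughout.

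\begin{hypothesis}\label{hyp}
We have $p>(e+2)n$ and $p>|\check\Sigma|$. For all $\Sigma'\subset\Sigma$ and $\check\Sigma'\subset\check\Sigma$, the groups $X^*(\bT)/\Z\Sigma'$ and $X_*(\bT)/\Z\check\Sigma'$ have no $p$-torsion.
\end{hypothesis}

This holds if $p>ce$, where $c$ depends only on $(\bG,V)$ over an algebraic closure. In particular, for a pair $(\bG,\bH)$ over a number field it holds at almost all places.

The hypothesis has several immediate consequences. Every torus of dimension at most $n$ splits over a Galois extension of degree prime to $p$. For a semisimple group of dimension at most $n$, the Weyl group and the center of the simply connected cover have order prime to $p$. If $\bD$ is a $\Sigma$-subgroup, then $|\pi_0(\bD)|$ is prime to $p$, and $\check\Sigma\cap X_*(\bD)$ spans $X_*(\bD)\otimes\Z_{(p)}$.

Moreover, $\exp$ is an equivariant, measure-preserving bijection from the topologically nilpotent elements of $\fg$ to the topologically unipotent elements of $G$. It matches the Moy--Prasad filtrations and lifts the exponential maps of the reductive quotients; see \cite[Appendix B]{DR1} and \cite[\S4.3]{FKS}.

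Let $\fq$ be a Lie lattice of topologically nilpotent elements, and let $\cL\subset\fg$ be a finitely generated $\fq$-stable $\fo$-module. Engel's theorem gives $\ad(\fq)^{en}\cL\subset p\cL$. The denominators in degree $k$ of the exponential and Campbell--Hausdorff series have $p$-adic order at most $(k-1)/(p-1)$. Hence, for $A,B\in\fq$ and $k\le3$,
\begin{equation}\label{bch}
\begin{gathered}
\log(\exp A\exp B)\in A+B+\tfrac12[A,B]+[\fq,[\fq,\fq]],\\
\Big(\Ad(\exp B)-\sum_{i<k}\ad(B)^i/i!\Big)\cL\subset\ad(B)^k\cL.
\end{gathered}
\end{equation}

Let $\Lambda$ be the group of values at $\varpi$ of the $F$-rational central cocharacters of $\bG$, and let $\Gamma=\Lambda\cap H$. Then $\Gamma$ is the stabilizer in $\Lambda$ of every point of $\Theta$. Let $T'$ be the group of elements of $T$ whose order modulo $\Lambda$ is finite and prime to $p$. Since $T/\Lambda T_{0+}$ is finite of order prime to $p$, we have $T=T'\times T_{0+}$.

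For an $F$-subgroup $\bD\subset\bT$, put
$$D'=D\cap T',\qquad \fd_r=\fd\cap\ft_r,\qquad \mathsf d=\fd_0/\fd_{0+}\subset\mathsf t=\ft_0/\ft_{0+}.$$
On $T'$, an algebraic character takes no value other than $1$ that is congruent to $1$. Therefore $D=D'\times\exp\fd_{0+}$. Finally, $\ft_0^\bullet=\ft^*_{0+}$ and $\ft_{0+}^\bullet=\ft_0^*$.

\subsection{Special tori and generic linear forms}\label{sec:special}

\begin{definition}
An element $Z\in\ft_0$ is {\bf good} if $\nu(Z)$ is zero or a unit for every $\nu\in\Sigma$. An element $Y\in\ft^*$ is {\bf good} if $Y(\ell)=0$ or $|Y(\ell)|\ge1$ for every $\ell\in\check\Sigma$.
\end{definition}

\begin{lemma}\label{good}
Every coset in $\ft_0/\ft_{0+}$ or in $\ft^*/\ft^*_{0+}$ contains a good element.
\end{lemma}

\begin{proof}
Let $E$ be the splitting field of $\bT$. Given $Z\in\ft_0$, let $\Sigma'=\{\nu\in\Sigma:|\nu(Z)|<1\}$. Since $X^*(\bT)/\Z\Sigma'$ has no $p$-torsion, the homomorphism $\Z\Sigma'\to\fp_E$ given by $Z$ extends to $X^*(\bT)$. Averaging an extension over ${\rm Gal}(E/F)$ gives $Z_1\in\ft_{0+}$ such that $Z-Z_1$ is good. The proof for $\ft^*$ is the same.
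\end{proof}

Fix a set $\mathscr Z$ of good representatives for $\mathsf t$, and write $\bar Z$ for the class of $Z$.

\begin{lemma}\label{fixed}
Let $z$ be an element of $T'$ or of $\mathscr Z$, and let $N\in\fg^z$ be topologically nilpotent. Then $z\exp N$, respectively $z+N$, fixes $y\in\Theta$ if and only if both $z$ and $N$ fix $y$.
\end{lemma}

\begin{proof}
Two distinct eigenvalues of $z$ on $V$ have a ratio not congruent to $1$, respectively a difference not congruent to $0$. So every eigenline of $z\exp N$, respectively $z+N$, lies in an eigenspace of $z$.
\end{proof}

Say that $\nu\in\Sigma$ {\it kills} $\bar Z$ if $|\nu(Z)|<1$.

\begin{definition}
For a subset $\mathsf e\subset\mathsf t$, let $\bS(\mathsf e)$ be the identity component of the common kernel of the elements of $\Sigma$ that kill $\mathsf e$. The $F$-tori $\bS(\mathsf e)$ are called {\bf special}.
\end{definition}

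The trivial torus is special. An element of $\Sigma$ that kills $\bar Z$ vanishes on its representative $Z\in\mathscr Z$. So if $\bD$ is a $\Sigma$-subgroup defined over $F$, or the identity component of one, then
\begin{equation}\label{special}
\nu|\bS(\mathsf e)=1\Leftrightarrow\nu\text{ kills }\mathsf e,\qquad
\bS(\mathsf e)\subset\bD\Leftrightarrow\mathsf e\subset\mathsf d,\qquad
Z\in\fd\Leftrightarrow\bar Z\in\mathsf d.
\end{equation}
In particular, $\bS=\bS(\mathsf s)$ if $\bS$ is special. The special torus $\bS\vee Z=\bS(\mathsf s\cup\{\bar Z\})$ has the same centralizer in $\bG$, and the same fixed points in $\bX$, as the pair $(\bS,Z)$.

Now let $\mu$ be a character of $T$. Let $\cB$ be the coset of $\ft_0^*$ consisting of the $Y\in\ft^*$ with $\mu(\exp A)=\psi(Y(A))$ for all $A\in\ft_{0+}$. Let $\mathscr S_\mu$ be the set of special tori $\bS$ with $\mu|S_{0+}=1$. For $\bS\in\mathscr S_\mu$, the set $\cB_\bS=\cB\cap\fs^\perp$ is a coset of $\ft_0^*\cap\fs^\perp$.

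\begin{definition}
An element $Y\in\cB_\bS$ is {\bf generic} if it is good and if every $\ell\in\check\Sigma$ with $Y(\ell)=0$ satisfies $|Y'(\ell)|<1$ for all $Y'\in\cB_\bS$.
\end{definition}

\begin{lemma}\label{generic}
Generic elements exist. Let $Y\in\cB_\bS$ be generic, and let $\bD\supset\bS$ be as in \eqref{special}. If $Y(\fd_0)\subset\fp$, then $Y|\fd=0$ and $\mathsf d=\mathsf s$.
\end{lemma}

\begin{proof}
For each $\ell\in\check\Sigma$, the set $\{Y\in\cB_\bS:|Y(\ell)|<1\}$ is either all of $\cB_\bS$ or has relative measure at most $1/q$. Since $q>|\check\Sigma|$, some point avoids all the sets of the second kind. Replace it by a good element congruent to it modulo $\ft^*_{0+}$. This element vanishes on $\check\Sigma\cap X_*(\bS)$, hence on $\fs$, and it is generic.

If $Y(\fd_0)\subset\fp$, then $|Y(\ell)|<1$, and so $Y(\ell)=0$, for all $\ell\in\check\Sigma\cap X_*(\bD)$. Thus $Y|\fd=0$. Genericity gives $|Y'(\ell)|<1$ for these $\ell$ and all $Y'\in\ft_0^*\cap\fs^\perp$. Since these $\ell$ span $X_*(\bD)\otimes\Z_{(p)}$, every linear form on $\mathsf t$ that vanishes on $\mathsf s$ vanishes on $\mathsf d$.
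\end{proof}

We fix a generic $Y_\bS\in\cB_\bS$ for each $\bS\in\mathscr S_\mu$, and define $\Theta_\bS$ as in the introduction. For $y\in\Theta_\bS$, the lemma applies to $\bD=\bT_y$. So $y$ determines $\bS$, and the sets $\Theta_\bS$ are disjoint.

\subsection{The moment map}\label{sec:moment}

Fix $t\in T'$ and $\bS\in\mathscr S_\mu$, and put $\bL=\bG^{t,\bS}$. A Borel subgroup $\mathbf B\supset\bT$ of $\bG$ has finitely many orbits on $\bX$ \cite{Bri}. The fixed locus of $(t,\bS)$ in such an orbit has tangent space $\mathfrak b^{t,\bS}y$ at $y$, so it is a finite union of orbits of $\mathbf B\cap\bL$. Hence $\bX^{t,\bS}$ is a finite union of spherical $\bL$-orbits. By the finiteness of Galois cohomology, $\Theta^{t,\bS}$ is a finite union of $L$-orbits.

Let $\Xi$ be one of these $L$-orbits, and let $\bX'$ be the $\bL$-orbit containing it. The twisted cotangent bundle
$$\bP=\{(y,Y)\in\bX'\times\fl^*:\ Y|\fl_y=\lambda_y|\fl_y\}$$
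is a symplectic $\bL$-variety with moment map $\Phi(y,Y)=Y$, and the fibers of $\bP\to\bX'$ are Lagrangian. For $Y\in\ft^*$, the form $Y-\lambda_y$ on $\fh_y$ is invariant under $t$ and $\bS$. So $(y,Y)\in\bP$ if and only if $Y|\fh_y=\lambda_y$.

Call $Y\in\ft^*$ {\it $\bL$-regular} if it vanishes on no coroot of $\bL$, and let $\bM\subset\bP$ be the inverse image of the set of such $Y$. This is a symplectic cross-section \cite[\S26]{GS}: it is smooth, and at $\xi=(y,Y)\in\bM$ there is an orthogonal decomposition
\begin{equation}\label{cross}
{\rm T}_\xi\bP=\fl/\ft\ \perp\ {\rm T}_\xi\bM,
\end{equation}
with the form $\pm Y([\cdot,\cdot])$ on the first summand. Let $\bT\bU$ be a Borel subgroup of $\bL$ over the splitting field of $\bT$. Then $\bM$ has pure dimension $2m$, where $m=\dim\bX'-\dim\bU$.

Let $\bM'$ be a geometric component of $\bM$ that has an $F$-point. Let $\bC$ be the kernel of the action of $\bT$ on $\bM'$, and put $\bA=\bT/\bC$. Then $\bS\subset\bC$ and $\Phi(\bM')\subset\fc^\perp$. Let $\mathscr U$ be the complement in $\fc^\perp$ of the kernels of those $\ell\in\check\Sigma$ that do not vanish identically on $\fc^\perp$.

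\begin{lemma}\label{torsor}
The group $\bC$ is a $\Sigma$-subgroup, $\dim\bA=m$, and the part of $\bM'$ above $\mathscr U$ is an $\bA$-torsor. For each $F$-point $(y,Y_1)$ of this torsor there is a morphism $u:\mathscr U\to\bU$, defined over the splitting field of $\bT$, such that $u(Y_1)=1$ and $Y\mapsto(u(Y)y,Y)$ is a section.
\end{lemma}

\begin{proof}
Let $\cO$ be a $\bT\bU$-orbit in $\bX'$ such that the part $\bM_\cO$ of $\bM$ above it is nonempty. Let $\bT_\cO$ be the image in $\bT$ of $(\bT\bU)_y$, for $y\in\cO$. Its codimension is $r=\dim\cO-\dim\bU y$. Conjugating a maximal torus of $(\bT\bU)_y$ into $\bT$ shows that $\ft_\cO$ is the Lie algebra of a $\Sigma$-subgroup.

For $y\in\cO$, the affine space
$$\mathcal A_y=\{Y\in\fl^*:\ Y|\fu=0,\ Y|\fl_y=\lambda_y|\fl_y\}$$
has dimension $\dim\bX'-\dim\bU y$, and restriction to $\ft$ maps it onto $\ft_\cO^\perp$. The group $\bU$ acts simply transitively on the elements of $\fu^\perp$ with a given $\bL$-regular restriction to $\ft$. So $\bU\times\bM_\cO$ is isomorphic to the set of $(y,Y)$ with $y\in\cO$, $Y\in\mathcal A_y$ and $Y|\ft$ $\bL$-regular. It follows that $\bM_\cO$ is irreducible of dimension $m+r$, and that $\Phi$ maps it onto the $\bL$-regular part of $\ft_\cO^\perp$ with irreducible fibers of dimension $m$.

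Exactly one piece $\bM_\cO$ is dense in $\bM'$, and for it $r=m$. Since $\bT_y\subset\bT_\cO$, each fiber of this piece is a single $\bT$-orbit. That orbit is Lagrangian, so the stabilizer of a point acts trivially on the tangent space, and hence on $\bM'$. The stabilizer is therefore $\bC$, and $\fc=\ft_\cO$. Every other piece of $\bM'$ maps into a proper subspace of $\fc^\perp$ cut out by elements of $\check\Sigma$, so its image misses $\mathscr U$.

For the last assertion, choose an affine section $Y\mapsto\widetilde Y$ of $\mathcal A_y\to\fc^\perp$ with $\widetilde Y_1=Y_1$, and let $u(Y)$ be the element of $\bU$ that carries $\widetilde Y$ to $Y$.
\end{proof}

\subsection{Volumes and numbers of orbits}\label{sec:count}

We keep this notation, put $Y=Y_\bS$, and assume that $Y$ is $\bL$-regular. Since $Y$ is good, all elements of $Y+\ft^*_{0+}$ are then $\bL$-regular. For a $T$-stable open subset $\Omega\subset\Xi$, put
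$$M(\Omega)=\bM(F)\cap\big(\Omega\times(Y+\ft^*_{0+})\big),\qquad
{\rm v}_{t,\bS}(\Omega)=\frac{\vol(\ft_0)}{\vol(T/\Lambda)}\,\vol(M(\Omega)/\Lambda).$$
We extend ${\rm v}_{t,\bS}$ additively to $T$-stable open subsets of $\Theta^{t,\bS}$.

\begin{proposition}\label{count}
The space $M(\Xi)/\Lambda$ is compact, the set $T\bs(\Xi\cap\Theta_\bS)$ is finite, and
$${\rm v}_{t,\bS}(\Xi)=\sum_{y\in T\bs(\Xi\cap\Theta_\bS)}\frac{|\mathsf s|}{|T'_y/\Gamma|}.$$
\end{proposition}

The difficulty is that $Y$ need not lie in $\mathscr U$, so the number of orbits in a fiber can vary on $Y+\ft^*_{0+}$. We prove the proposition after two lemmas. The first lets us shrink this ball toward $Y$, and the second describes $\bM$ near the fiber above $Y$. In both, $\bM'$ is a component that meets $M(\Xi)$. By Lemma \ref{generic}, we then have $Y\in\fc^\perp$ and $\mathsf c=\mathsf s$.

For $Y'\in\mathscr U(F)$, let $n_\Xi(Y')$ be the number of $T$-orbits of points $(y,Y')\in\bM'(F)$ with $y\in\Xi$. By Lemma \ref{torsor},
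\begin{equation}\label{nbound}
\sum_\Xi n_\Xi(Y')\le[\bA(F):T/C]\le|H^1(F,\bC)|.
\end{equation}

\begin{lemma}\label{scale}
If $v\in\fc^\perp\cap\ft^*_{0+}$ and $Y+v\in\mathscr U$, then $n_\Xi(Y+\varpi^jv)=n_\Xi(Y+v)$ for all sufficiently divisible $j>0$.
\end{lemma}

\begin{proof}
Let $E/F$ be a Galois extension of degree prime to $p$ that splits $\bT$. Let $R=E\langle z\rangle[z^{-1}]$, where $E\langle z\rangle$ is the Tate algebra. This is a principal ideal domain with unit group $E^\times z^\Z(1+\fp_E\fo_E\langle z\rangle)$. Let $R_\infty$ be the union of the analogous rings in the variables $z^{1/k}$, for $k$ prime to $p$. An element of $R_\infty$ can be evaluated at $z=1$, and at $z=\varpi^j$ when $j$ is sufficiently divisible.

Call an $R_\infty$-point of an algebraic group {\it based} if its value at $z=1$ is the identity. The based points of an $E$-split torus form a $\Z_{(p)}$-module, so they have trivial $H^1$ for ${\rm Gal}(E/F)$. By Kummer theory, a central isogeny whose kernel over $E$ is a product of groups of roots of unity of order prime to $p$ is bijective on based points. Since $|\pi_0(\bC)|$ is prime to $p$, every based point of $\bA$ lifts to a based point of $\bT$.

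If $\ell$ is one of the forms defining $\mathscr U$, then either $Y(\ell)=0\ne v(\ell)$ or $|Y(\ell)|>|v(\ell)|$. So $Y+zv$ is an $R$-point of $\mathscr U$. The torsor $\bM'$ has a section $\xi_0$ above it, because $R$ is principal. The Galois conjugates of $\xi_0$ define a cocycle in $\bA(R)$, which is the product of a constant cocycle and a based one. After modifying $\xi_0$ over $R_\infty$, we may assume that the cocycle is constant. Then, for $a\in\bA(E)$, the section $a\xi_0$ is Galois invariant if and only if its value at $1$ is, and likewise at $\varpi^j$. This gives a $T$-equivariant bijection between the $F$-points of $\bM'$ above $Y+v$ and those above $Y+\varpi^jv$.

It remains to show that this bijection preserves the $L$-orbit of the first coordinate. There are finitely many $T$-orbits, so we may treat them one at a time and enlarge $E$ as needed. Let $\xi$ be an invariant section, with value $(y,Y+v)$ at $1$. It differs from the section in Lemma \ref{torsor} by a based point of $\bA$. Hence $\xi=(gy,Y+zv)$ for a based point $g$ of $\bL$. The cocycle $h_\gamma=g^{-1}\gamma(g)$ consists of based points of $\bL_y$. These lie in $\bL_y^\circ$, since $R_\infty$ is a domain.

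Let $\bJ$ be the reductive quotient of $\bL_y^\circ$, and assume that $E$ splits $\bJ$. The image of $h_\gamma$ lifts uniquely to a based cocycle in $\bJ_{\rm sc}\times Z(\bJ)^\circ$. Its second component is a coboundary. At $z=\varpi^j$, its first component is a coboundary by Kneser's theorem that $H^1(F,\bJ_{\rm sc})$ is trivial \cite{Kne}. Unipotent groups also have trivial $H^1$, so $h_\gamma(\varpi^j)$ is trivial in $H^1(F,\bL_y^\circ)$. Therefore $g(\varpi^j)y\in Ly$.
\end{proof}

\begin{lemma}\label{slice}
Let $\xi=(y,Y)\in\bM'(F)$ with $y\in\Xi$. Put $\bD=\bT_y$ and $\cN=(\ft\xi)^\perp/\ft\xi$, and let $\omega$ be the symplectic form on $\cN$. Then
$$\cN_0=\{w\in\cN:\ \omega(Aw,w)\in\fp\text{ for all }A\in\fd_0\}$$
is a $D$-stable self-dual lattice, and $[D':C']\le2^{\dim\bT}$.
\end{lemma}

\begin{proof}
The group $\bD/\bC$ acts faithfully on ${\rm T}_\xi\bM$, and trivially on $\ft\xi$ and its dual. So it acts faithfully on $\cN$. Since $\dim\cN=2\dim(\bD/\bC)$, it is a maximal torus of ${\rm Sp}(\cN)$. It is anisotropic, because a split subtorus of $\bD$ is central in $\bG$ and hence acts trivially on $\bX$.

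We may therefore write $\cN=\bigoplus E_i$, where each $E_i/F_i$ is a quadratic extension of fields that are tame over $F$, and $\bD/\bC$ is the product of the norm-one tori. The form on $E_i$ is $\tr_{E_i/F}(\delta_ia\bar b)$ with $\bar\delta_i=-\delta_i$. Since $|\pi_0(\bC)|$ is prime to $p$, the lattice $\fd_0$ maps onto $\bigoplus\{a\in\fo_{E_i}:\bar a=-a\}$.

Lemma \ref{generic} gives $\mathsf d=\mathsf c$. Hence no such $a$ is a unit, and every $E_i/F_i$ is ramified. After rescaling, $\delta_i$ is a uniformizer of $E_i$, and then $\cN_0=\bigoplus\fo_{E_i}$. This lattice is self-dual by tameness. Finally, $D'/C'$ embeds in the prime-to-$p$ torsion of the product of the norm-one groups, which is $\prod\{\pm1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
If $\bD$ is $\bC$ or a stabilizer $\bT_y$, then $\fd^\perp\cap\ft^*_{0+}$ is dual to $\ft_0/\fd_0$. So
\begin{equation}\label{unit}
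\frac{\vol(\ft_0)}{\vol(T/\Lambda)}\,\vol(T/D\Lambda)\,\vol(\fd^\perp\cap\ft^*_{0+})=\frac{\vol(\fd_0)}{\vol(D/\Gamma)}=\frac{|\mathsf d|}{|D'/\Gamma|}.
\end{equation}
Fix $\bM'$. Let $M_j$ be the part of $M(\Xi)\cap\bM'$ above $Y+\varpi^j\ft^*_{0+}$, and put
$${\rm v}_j=q^{jm}\,\frac{\vol(\ft_0)}{\vol(T/\Lambda)}\,\vol(M_j/\Lambda).$$
Then ${\rm v}_0$ is the contribution of $\bM'$ to ${\rm v}_{t,\bS}(\Xi)$. Integrating along the Lagrangian fibration above $\mathscr U$ and using \eqref{unit}, we obtain
\begin{equation}\label{vj}
{\rm v}_j=\frac{|\mathsf s|}{|C'/\Gamma|}\oint_{\fc^\perp\cap\ft^*_{0+}}n_\Xi(Y+\varpi^jv)\,dv.
\end{equation}
By \eqref{nbound} this is finite. By Lemma \ref{scale} and dominated convergence, ${\rm v}_{k!}\to{\rm v}_0$ as $k\to\infty$.

Next we prove compactness. Choose a small $T$-stable Lie lattice $\fj\subset\fl$, and put $J=\exp\fj$. The set $\Ad^*(J)(Y+\ft^*_{0+})$ is compact and open in $\fl^*$, so it is stable under translation by a lattice $\cL\subset\fj^\bullet$. The points of $\bP(F)$ above this set and above $\Xi$ form the set $J\cdot M(\Xi)$. It has finite volume modulo $\Lambda$, by \eqref{cross} and \eqref{vj}. By Lemma \ref{fixed}, each orbit $Jy$ injects into $\Xi/\Lambda$. If $M(\Xi)$ has a point above $y$, then $Jy$ contributes at least
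$$\vol(\fj/\fj_y)\,\vol(\cL\cap\fl_y^\perp)\ge[\fj^\bullet:\cL]^{-1}$$
to that volume. So $M(\Xi)$ lies above finitely many $\Lambda J$-orbits, and it is compact modulo $\Lambda$. The group $TJ/\Gamma$ has open orbits and compact stabilizers on $\Xi$, so $T/\Gamma$ acts properly.

Now let $\xi$, $\bD$ and $\cN$ be as in Lemma \ref{slice}. Choose a $D$-stable decomposition ${\rm T}_\xi\bM=\ft\xi\oplus\fd^\perp\oplus\cN$, in which $d\Phi$ is the projection on the middle summand. Linearizing the action of the diagonalizable group $\bD$ at $\xi$ identifies a neighborhood of $T\xi$ with $T\times^D\mathcal V$, where $\mathcal V$ is a small neighborhood of $0$ in $\fd^\perp\oplus\cN$. The Liouville measure becomes the product measure. On $\mathcal V$ we have
$$\Phi(u,w)=Y+u+P(w)+O(|u|^2+|u||w|+|w|^3),$$
where $P$ is quadratic and $P(w)(A)=\pm\frac12\omega(Aw,w)$ for $A\in\fd$.

Consider the set of $(u,w)$ with $u+P(w)\in\ft^*_{0+}$. It projects onto $\cN_0$, and its fibers are cosets of $\fd^\perp\cap\ft^*_{0+}$. In particular it is compact, so $|u+P(w)|$ is comparable to $\max(|u|,|w|^2)$. Hence $T\xi$ is isolated in the fiber above $Y$. Moreover, for large even $j$,
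$$M_j\cap\mathcal V=\{(\varpi^ju,\varpi^{j/2}w):\ u+P(w)\in\ft^*_{0+}\}.$$
Since $\vol(\cN_0)=1$ and $\dim\fd^\perp+\frac12\dim\cN=m$, this set has volume $q^{-jm}\vol(\fd^\perp\cap\ft^*_{0+})$.

By compactness there are finitely many orbits $T\xi$, and their neighborhoods cover $M_j$ for large $j$. So \eqref{unit} gives ${\rm v}_j=\sum_{T\xi}|\mathsf s|/|T'_y/\Gamma|$ for large even $j$. This is therefore also the value of ${\rm v}_0$. Summing over $\bM'$ completes the proof.
\end{proof}

\section{Distinguished non-singular supercuspidal representations}

\subsection{Background}

We recall the construction of $\pi(\mu)$ from \cite{Yu,Kal1,Kal2}. A Howe factorization of $\mu$ \cite[\S3.6]{Kal1} provides twisted Levi subgroups $\bT\subset\bG^0\subset\dots\subset\bG^d=\bG$, depths $0<r_0<\dots<r_{d-1}$, and characters $\phi_i$ of $G^i$ that are trivial on the image of $G^i_{\rm sc}$. If $\phi=\prod\phi_i|G^0$, then $\mu=\mu_-\cdot(\phi|T)$ with $\mu_-$ of depth zero.

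There is a $\bG^0$-invariant element $Y_+\in\cB$ such that $\phi(\exp A)=\psi(Y_+(A))$ for topologically nilpotent $A\in\fg^0$. For a root $\alpha$ of $\bG^{i+1}$ that is not a root of $\bG^i$, put $r_\alpha=r_i$; then $|Y_+(\check\alpha)|=q^{r_\alpha}$. For a root of $\bG^0$, put $r_\alpha=0$; then $Y_+(\check\alpha)=0$.

Let $x$ be the point of the reduced building attached to $\bT$, and let $\mathsf G$ be the reductive quotient of $\bG^0$ at $x$.

\begin{definition}\label{nonsing}
The pair $(\bT,\mu)$ is a {\bf non-singular elliptic pair} if:
\begin{itemize}
\item[(1)] No root of $\bG^0$ is trivial on the maximal unramified subtorus of $\bT$. Then $\bT$ determines a maximal torus $\mathsf T$ of $\mathsf G$.
\item[(2)] The character of $\mathsf T(\ff)$ given by $\mu_-$ is non-singular in $\mathsf G$, in the sense of \cite[Definition 5.15]{DL}.
\end{itemize}
\end{definition}

This is the weaker of the two notions of non-singularity in \cite{Kal2}. Tame elliptic regular pairs satisfy it: for them $\mu_-$ is in general position, hence non-singular by \cite[Corollary 5.18]{DL}. From now on $(\bT,\mu)$ is a non-singular elliptic pair. The next lemma shows that the results of \S\ref{sec:count} always apply.

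\begin{lemma}\label{regular}
For every $\bS\in\mathscr S_\mu$, the element $Y_\bS$ is $\bG^\bS$-regular.
\end{lemma}

\begin{proof}
Let $\alpha$ be a root that is trivial on $\bS$. If $r_\alpha>0$, then $|Y_\bS(\check\alpha)|>1$. Otherwise, let $\beta$ be the sum of the inertia orbit of $\alpha$. It is nonzero by condition (1). Using an invariant inner product, we see that $0<\langle\beta,\check\alpha\rangle\le3\dim\bG<p$. Since $\beta$ is inertia invariant and trivial on $\bS$, it is an integral linear combination, over an unramified extension, of elements of $\ft_0^*\cap\fs^\perp$. One of these elements takes a unit value on $\check\alpha$. So $Y_\bS(\check\alpha)\ne0$ by genericity.
\end{proof}

Put
$$K_1=G^0_{x,0+}G^1_{x,r_0/2}\cdots G^d_{x,r_{d-1}/2},\qquad K=TG^0_{x,0}K_1.$$
Define $K_+\subset K_1$ by replacing each $r_i/2$ with $(r_i/2)+$. Let $\fk_+\subset\fk_1$ be the corresponding lattices, and put $\fk=\fg^0_{x,0}+\fk_1$. The root space decomposition gives
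$$\fk/\fk_+=\mathsf g\oplus W,\qquad \mathsf g={\rm Lie}(\mathsf G)(\ff),\qquad W=\fk_1/\fk_+.$$
We write $(\bar A,A_W)$ for the image of $A\in\fk$. We have $[\fk_1,\fk_1]\subset\fk_+$, and there is a symplectic form $\omega$ on $W$ such that
$$Y_+([A,B])\bmod\fp=\omega(A_W,B_W)\qquad(A,B\in\fk).$$
Let $\fk^{\rm nil}$ be the set of $A\in\fk$ with $\bar A$ nilpotent.

Let $\Weil_W$ be the Weil representation of ${\rm Sp}(W)$, and let $\tau(w)$ be the Heisenberg operators on its space, so that $\tau(w)\tau(w')=\psi(\frac12\omega(w,w'))\tau(w+w')$. By \eqref{bch}, the formula
\begin{equation}\label{eta}
\eta(k\exp B)=\phi(k)\,\psi(Y_+(B))\,\Weil_W(k)\,\tau(B_W)\qquad(k\in TG^0_{x,0},\ B\in\fk_1)
\end{equation}
defines a representation of $K$. It is the representation that Yu attaches to $(\phi_0,\dots,\phi_d)$. Indeed, both restrict to the unique irreducible representation of $K_1$ on which $K_+$ acts by $\psi\circ Y_+\circ\log$, and they have the same nowhere vanishing character on $TG^0_{x,0}$.

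Let $\rho$ be the Deligne--Lusztig representation $\pm R_{\mathsf T}^{\mathsf G}(\mu_-)$, extended to $K/K_1$ through the action of $T$ on the Deligne--Lusztig variety, as in \cite[\S3.4]{Kal1} and \cite{Kal2}. Then
$$\kappa=\rho\otimes\eta,\qquad\pi(\mu)={\rm ind}_K^G(\kappa).$$
This is a finite direct sum of irreducible supercuspidal representations, and it is irreducible if $(\bT,\mu)$ is regular. As in \cite{Hak}, we use Yu's normalization. The normalization of \cite{FKS} differs by a quadratic twist of $\mu$.

Below, $\bL$ always denotes the connected centralizer of a collection of $F$-subtori of $\bT$ and elements of $T'$ or $\mathscr Z$. Using only the roots of $\bL$ in these constructions, we obtain $K_L$, $K_{L,1}$, $K_{L,+}$, $\fk_L=\fk\cap\fl$, $W_L$ and $\eta_L$. The group $\mathsf L$ that replaces $\mathsf G$ is the corresponding connected centralizer in $\mathsf G$.

\subsection{The signs $\sgn(\bS)$ and the characters $\varepsilon_\bS$}\label{sec:signs}

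For a root $\alpha$, let $F_\alpha$ be its field of definition, with residue field $\ff_\alpha$. Let $\Psi$ be the set of roots for which the filtration of $\fg_\alpha(F_\alpha)$ at $x$ jumps at $r_\alpha/2$. The space
$$\mathbb W_L=\fk_L/(\fk_{L,+}+\ft_0)=\mathsf l/\mathsf t\oplus W_L$$
is a sum of $\ff_\alpha$-lines, one for each Galois orbit of roots of $\bL$ in $\Psi$.

An orbit is {\it symmetric} if it is stable under $\alpha\mapsto-\alpha$. For a symmetric orbit in $\Psi$, the associated involution of $\ff_\alpha$ is nontrivial. When $r_\alpha=0$ this follows from Definition \ref{nonsing}(1), and when $r_\alpha>0$ it follows from the nondegeneracy of $\omega$.

Let $\sigma(\bL)=(-1)^k$, where $k$ is the number of symmetric orbits of roots of $\bL$ in $\Psi$. Write $\sigma=\sigma^-\sigma^+$, where $\sigma^-$ counts the orbits with $r_\alpha=0$. Then $\sigma^-(\bL)$ is the usual Deligne--Lusztig sign, given by the difference of the $\ff$-ranks of $\mathsf L$ and $\mathsf T$.

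For $\alpha\in\Psi$ and $t\in T$, the reduction of $\alpha(t)$ lies in $\ff_\alpha^\times$, and in its norm-one subgroup when the orbit of $\alpha$ is symmetric. Let $\epsilon_\alpha(t)$ be the value on it of the nontrivial quadratic character of $\ff_\alpha^\times$, respectively of the norm-one subgroup. As in \cite{DS}, let $\eram=\prod\epsilon_\alpha$, where $\alpha$ runs over the elements of $\Psi$ with $r_\alpha>0$, modulo the Galois group and $\pm1$.

\begin{definition}
For $\bS\in\mathscr S_\mu$, $t\in T'$ and $u\in T_{0+}$, put
$$\sgn(\bS)=\sigma(\bG)\,\sigma(\bG^\bS),\qquad\varepsilon_\bS(tu)=\eram(t)\,\sigma(\bG^\bS)\,\sigma(\bG^{t,\bS}).$$
\end{definition}

Let $\leg$ be the quadratic character of $\ff^\times$. The first formula below is the character formula for the Weil representation \cite{Ger,GH}. The second is the evaluation of a quadratic Gauss sum.

\begin{fact}\label{weil}
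Let $W'$ be a symplectic $\ff$-space of dimension $2k$. If $g\in{\rm Sp}(W')$ has no eigenvalue $1$, and $A\in\mathfrak{sp}(W')$ is invertible, then
\begin{gather*}
\tr\Weil_{W'}(g)=\leg\big((-1)^k\det(g-1)\big),\\
q^{-k}\sum_{w\in W'}\psi\big(-\tfrac12\omega(w,Aw)\big)=\leg\big((-1)^k\det A\big).
\end{gather*}
\end{fact}

Both right-hand sides depend only on semisimple parts. Suppose that $g=t\in T'$ and $A=\bar Z\in\mathsf t$. If $W'$ is the sum of the lines of two opposite asymmetric orbits, the two values are $\epsilon_\alpha(t)$ and $1$. If $W'$ is the line of a symmetric orbit, they are $-\epsilon_\alpha(t)$ and $-1$.

\begin{lemma}\label{character}
If $y\in\Theta_\bS$, then $\varepsilon_\bS|T_y$ is a character.
\end{lemma}

\begin{proof}
Apply \S\ref{sec:moment} with $\bL=\bG^\bS$ and $\xi=(y,Y_\bS)$. By Lemma \ref{slice}, the second summand of \eqref{cross} contains a $T_y$-stable self-dual lattice. In the first summand, the images of $\fk_L$ and $\fk_{L,+}$ are dual lattices. So ${\rm T}_\xi\bP$ contains a $T_y$-stable lattice $\cL$ whose dual satisfies $\cL^\bullet/\cL=\mathbb W_L$.

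The tangent space to the fiber of $\bP\to\bX'$ is a $T_y$-stable Lagrangian. Its intersection with $\cL^\bullet$ maps onto a $T_y$-stable Lagrangian $\mathsf F\subset\mathbb W_L$. For $t\in T'_y$, the Schr\"odinger model shows that the sign of $\tr\Weil_{\mathbb W_L}(t)$ is $\leg\det(t|\mathsf F)$. By Fact \ref{weil}, the same sign is $\sigma(\bL)\sigma(\bL^t)$ times a fixed product of the characters $\epsilon_\alpha(t)$. So $t\mapsto\sigma(\bL)\sigma(\bL^t)$ is a character of $T'_y$.
\end{proof}

\subsection{Calculating $\Hom_{K_y}(\kappa,\chi_y)$}

\subsubsection{Two formulas over the residue field}

Let $Q_{\mathsf T}^{\mathsf L}$ denote the Green function. The first formula is \cite[Theorem 4.2]{DL}, extended to $K/K_1$ in \cite[\S3.4]{Kal1} and \cite[Part 1]{CO}.

\begin{fact}\label{DL}
If the image of $k\in K$ in $K/K_1$ has Jordan decomposition $su$, then
$$\tr\rho(k)=\sigma^-(\bG)\sum_{t\in T'}\mu_-(t)\sum_g Q^{\mathsf G^t}_{\mathsf T}(g^{-1}ug),$$
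where $g$ runs over the cosets in $\mathsf G(\ff)/\mathsf G^t(\ff)$ such that $g^{-1}sg$ is the image of $t$.
\end{fact}

The second is due to Springer and Kazhdan \cite{Spr,Kaz}; see \cite[\S7.3]{Let}.

\begin{fact}\label{SK}
If $\bar Y\in\mathsf t^*$ is regular for $\mathsf L$, and $A=A_s+A_n\in\mathsf l$, then
$$|\mathsf l/\mathsf t|^{-1/2}\sum_{Y'\in\mathsf L(\ff)\bar Y}\psi(Y'(A))=\sigma^-(\bL)\sum_{Z\in\mathscr Z}\psi(\bar Y(\bar Z))\sum_gQ_{\mathsf T}^{\mathsf L^Z}(\exp(g^{-1}A_ng)),$$
where $g$ runs over the cosets in $\mathsf L(\ff)/\mathsf L^Z(\ff)$ such that $g^{-1}A_sg=\bar Z$.
\end{fact}

\subsubsection{$p$-unipotent elements}

For $A\in\fk_L$, put
$$\vartheta_L(A)=|W_L|^{1/2}\oint_{K_{L,1}}\psi\big(Y_+(\Ad(k)A)\big)\,dk.$$
This function is $K_L$-invariant. Expanding $\Ad(k)$ by \eqref{bch} gives
\begin{equation}\label{gauss}
\vartheta_L(A)=\psi(Y_+(A))\,|W_L|^{-1/2}\sum_{w\in W_L}\psi\big(\omega(w,A_W)-\tfrac12\omega(w,\bar Aw)\big).
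\end{equation}

\begin{lemma}\label{kirillov}
If $N\in\fk_L^{\rm nil}$, then $\tr\eta_L(\exp N)=\vartheta_L(N)$.
\end{lemma}

\begin{proof}
Choose a Borel $\ff$-subgroup $\mathsf B$ of $\mathsf L$, with unipotent radical $\mathsf N$, such that $\bar N\in\mathsf n$. Let $\mathfrak n\subset\fk_L$ be the inverse image of $\mathsf n$. Choose an $\mathsf n$-stable Lagrangian $\mathsf F\subset W_L$, and put $\fq=\{A\in\mathfrak n:A_W\in\mathsf F\}$. Then $\fq$ is a Lie lattice with $Y_+([\fq,\fq])\subset\fp$. So $\psi\circ Y_+\circ\log$ is a character of $\exp\fq$. Let $\eta'$ be the representation of $\exp\mathfrak n$ that it induces.

For $A\in\mathfrak n$, the quadratic term in \eqref{gauss} vanishes on $\mathsf F$. Hence the average of $\psi(Y_+(\Ad(k)A))$ over $K_{L,1}\cap\exp\fq$ is $\psi(Y_+(A))$ if $A\in\fq$, and is $0$ otherwise. The formula for an induced character now gives $\tr\eta'(\exp A)=\vartheta_L(A)$.

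By \eqref{eta} and \eqref{gauss}, $\eta'$ and $\eta_L$ have the same irreducible restriction to $K_{L,1}$. So on $\exp\mathfrak n$ they differ by a unique character of $\mathsf N(\ff)$. The traces of both are restrictions of $K_L$-invariant functions, so this character is $\mathsf B(\ff)$-invariant. Since $q>3$, it is trivial.
\end{proof}

Define a function $Q_L$ on $\fk_L$, supported on $\fk_L^{\rm nil}$, by
$$Q_L(N)=\sigma^-(\bL)\,Q_{\mathsf T}^{\mathsf L}(\exp\bar N)\,\vartheta_L(N).$$

\subsubsection{The character of $\kappa$ and its Lie algebra analogue}

Let $Y\in\cB$ be good and $\bL$-regular. Give $K_L/T$ the measure that is self-dual for the form $Y([\cdot,\cdot])$ on $\fl/\ft$, and put
$$f_{L,Y}(A)=\int_{K_L/T}\psi\big(Y(\Ad(k)^{-1}A)\big)\,dk\qquad(A\in\fk_L).$$
The images of $\fk_L$ and $\fk_{L,+}$ in $\fl/\ft$ are dual lattices, so
\begin{equation}\label{volume}
\vol(K_{L,+}T/T)=|\mathbb W_L|^{-1/2}=\vol(\ft_0)/\vol(\fk_L).
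\end{equation}
The image $\bar Y$ of $Y-Y_+$ in $\mathsf t^*$ is regular for $\mathsf L$. Since $Y_+$ is fixed by $G^0$ and $K_{L,1}$ acts trivially on $\mathsf l$, it follows that
\begin{equation}\label{product}
f_{L,Y}(A)=\vartheta_L(A)\cdot|\mathsf l/\mathsf t|^{-1/2}\sum_{Y'\in\mathsf L(\ff)\bar Y}\psi(Y'(\bar A)).
\end{equation}

Let $z$ be an element of $T'$ or of $\mathscr Z$. Let $C_z$ be the set of elements $z\exp N$, respectively $z+N$, with $N\in\fk^{\rm nil}_{L^z}$. Let $h_z$ be the function on $K_L$, respectively $\fk_L$, that takes the value $Q_{L^z}(N)$ at such an element and vanishes outside $C_z$. Put
$$\Ind^Lh_z(k)=\sum_{g\in K_L/K_{L^z}}h_z(g^{-1}kg).$$

\begin{proposition}\label{charformula}
The following sums have finitely many nonzero terms at each point, and
\begin{align*}
\tr\kappa&=\sum_{t\in T'}\mu(t)\,\eram(t)\,\sigma(\bG)\sigma(\bG^t)\,\Ind^Gh_t,\\
f_{L,Y}&=\sum_{Z\in\mathscr Z}\psi(Y(Z))\,\sigma(\bL)\sigma(\bL^Z)\,\Ind^Lh_Z.
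\end{align*}
\end{proposition}

\begin{proof}
Filter $\fk_{L,1}$ by its intersections with the lattices $\fg_{x,r}$. For $c\in C_z$, the operator $1-\Ad(c)$, respectively $\ad(c)$, is invertible on each graded piece of $\fk_{L,1}/\fk_{L^z,1}$. By successive approximation, an element congruent to a point of $C_z$ modulo $K_{L,1}$, respectively $\fk_{L,1}$, is conjugated into $C_z$ by a unique coset in $K_{L,1}/K_{L^z,1}$. So the cosets $g\in K_L/K_{L^z}$ with $g^{-1}kg\in C_z$ correspond bijectively to the cosets in Fact \ref{DL}, respectively Fact \ref{SK}.

In view of $\kappa=\rho\otimes\eta$ and \eqref{product}, it remains to show that on $C_t$ and $C_Z$ we have
\begin{align*}
\tr\eta(t\exp N)&=\phi(t)\,\eram(t)\,\sigma^+(\bG)\sigma^+(\bG^t)\,\vartheta_{G^t}(N),\\
\vartheta_L(Z+N)&=\psi(Y_+(Z))\,\sigma^+(\bL)\sigma^+(\bL^Z)\,\vartheta_{L^Z}(N).
\end{align*}
For the first identity, write $W=W_{G^t}\perp W'$. By \eqref{eta}, the trace is $\phi(t)\tr\eta_{G^t}(\exp N)$ times the trace in $\Weil_{W'}$ of an element with semisimple part $t$. Now apply Lemma \ref{kirillov} and Fact \ref{weil}. For the second, write $W_L=W_{L^Z}\perp W'$. The sum in \eqref{gauss} factors accordingly, and Fact \ref{weil} evaluates the factor belonging to $W'$.
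\end{proof}

\subsubsection{Descent to fixed points}

The group $\Lambda K_1$ has finite index in $K$, and $(\Lambda K_1)_y=\Gamma K_{1,y}$ by Lemma \ref{fixed}. So $K_y/\Gamma$ is compact. For a $K_L$-orbit $\Omega=K_Ly$ in $\Theta$ and a $K_L$-invariant function $f$ on $\fk_L$, put
$$I_L(\Omega,f)=\frac1{\vol(K_{L,y}/\Gamma)}\int_{\fk_L\cap\fh_y}f(A)\,\psi(-\lambda_y(A))\,dA,\qquad c_L(\Omega)=I_L(\Omega,Q_L).$$
We extend both additively to finite unions of orbits. If $z$ lies in $T'$ or $\mathscr Z$, or is a special torus, then $\Omega^z$ is a finite union of $K_{L^z}$-orbits. Indeed, these orbits are open in $\Omega^z$, and $\Omega^z/\Lambda$ is compact.

\begin{lemma}\label{descent}
Suppose that $\mu|\Gamma=\chi|\Gamma$. For $y\in\Theta$,
\begin{multline}\label{groupdescent}
\dim\Hom_{K_y}(\kappa,\chi_y)=\sum_{t\in T'/\Gamma}\ \sum_{y'\in K_{G^t}\bs(Ky)^t}\mu(t)\,\chi_{y'}(t)^{-1}\,\eram(t)\\
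\times\sigma(\bG)\sigma(\bG^t)\,c_{G^t}(K_{G^t}y').
\end{multline}
For a $K_L$-orbit $\Omega$ and a good $\bL$-regular $Y\in\cB$,
\begin{equation}\label{liedescent}
I_L(\Omega,f_{L,Y})=\sum_{Z\in\mathscr Z}\psi(Y(Z))\,\sigma(\bL)\sigma(\bL^Z)\,c_{L^Z}(\Omega^Z).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{groupdescent} is the average of $\chi_y^{-1}\tr\kappa$ over $K_y/\Gamma$. Insert Proposition \ref{charformula}, and rewrite the sum over $T'$ of integrals over $K_y/\Gamma$ as a sum over $T'/\Gamma$ of integrals over $K_y$.

By Lemma \ref{fixed}, a coset $g$ contributes to $\Ind^Gh_t$ on $K_y$ only if $y'=g^{-1}y$ is fixed by $t$. The double cosets $K_ygK_{G^t}$ with this property correspond to the $K_{G^t}$-orbits in $(Ky)^t$. To compute the contribution of one of them, we may conjugate and assume that $y'=y$. The conjugation map
$$K_y\times^{K_{G^t,y}}(C_t\cap K_y)\to K_y$$
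has Jacobian $|\det(1-\Ad(c)\,|\,\fh_y/\fh_y^t)|=1$ at every $c\in C_t\cap K_y$. So the contribution is
$$\frac{\vol(K_y/K_{G^t,y})}{\vol(K_y/\Gamma)}\int_{C_t\cap K_y}h_t\,\chi_y^{-1}=\chi_y(t)^{-1}\,c_{G^t}(K_{G^t}y).$$
This proves \eqref{groupdescent}. The proof of \eqref{liedescent} is the same, using $|\det(\ad(c)\,|\,\fl_y/\fl_y^Z)|=1$ and $\lambda_y(Z)=0$.
\end{proof}

\subsubsection{Fourier and M\"obius inversion}

\begin{lemma}\label{fourier}
Let $\bL=\bG^{t,\bS}$ and $Y=Y_\bS$, where $t\in T'$ and $\bS\in\mathscr S_\mu$. For every $K_L$-orbit $\Omega\subset\Theta^{t,\bS}$, we have $I_L(\Omega,f_{L,Y})={\rm v}_{t,\bS}(\Omega)$.
\end{lemma}

\begin{proof}
With our choice of measures, the coadjoint action map
$$K_L/T\times(Y+\ft^*_{0+})\to\fl^*$$
has Jacobian $1$. It is also injective. Indeed, an element of $K_L$ carrying one point of $Y+\ft^*_{0+}$ to another normalizes $\bT$ and preserves this coset. Its image in the Weyl group has order prime to $p$, so it fixes a point of the coset. That point is $\bL$-regular, so the element lies in $T$.

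By \eqref{bch}, the image of $K_{L,+}T/T\times(Y+\ft^*_{0+})$ is contained in $Y+\fk_L^\bullet$. It is compact and, by \eqref{volume}, has the same volume as this coset. So the two are equal. The full image $\mathcal W$ of the action map is therefore a union of cosets of $\fk_L^\bullet$. Hence the function
$$A\mapsto\vol(\ft_0)\int_{\mathcal W}\psi(Y'(A))\,dY'$$
equals $f_{L,Y}$ on $\fk_L$ and vanishes elsewhere on $\fl$.

Fourier inversion on $\fl_y$ now gives
$$I_L(\Omega,f_{L,Y})=\frac{\vol(\ft_0)}{\vol(K_L/\Lambda)}\,\vol(\Omega/\Lambda)\,\vol\{Y'\in\mathcal W:\ Y'|\fl_y=\lambda_y|\fl_y\}.$$
The product of the last two factors is the Liouville volume of $K_L\cdot M(\Omega)\cong K_L\times^TM(\Omega)$ modulo $\Lambda$. By \eqref{cross}, this volume is $\vol(K_L/T)\vol(M(\Omega)/\Lambda)$.
\end{proof}

\begin{proposition}\label{mobius}
Let $t\in T'$, and let $\Omega$ be a $K_{G^t}$-orbit in $\Theta^t$. Then
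$$\sigma(\bG^t)\,c_{G^t}(\Omega)=\sum_{\bS\in\mathscr S_\mu}\frac{\sigma(\bG^{t,\bS})}{|\mathsf s|}\,{\rm v}_{t,\bS}(\Omega^\bS).$$
\end{proposition}

\begin{proof}
For a special torus $\bS$, put $c(\bS)=\sigma(\bG^{t,\bS})\,c_{G^{t,\bS}}(\Omega^\bS)$. Define numbers $a(\bS)$ by M\"obius inversion on the finite set of special tori:
$$c(\bS)=\sum_{\bS'\supset\bS}a(\bS').$$
Translation by $A\in\fs_{0+}$ multiplies the integrands defining $c(\bS)$ by $\mu(\exp A)$. So $c$ vanishes outside $\mathscr S_\mu$. Since $\mathscr S_\mu$ is closed under passage to special subtori, $a$ also vanishes outside $\mathscr S_\mu$.

Let $\bS\in\mathscr S_\mu$. By Lemma \ref{fourier}, \eqref{liedescent} and \eqref{special},
$$\sigma(\bG^{t,\bS})\,{\rm v}_{t,\bS}(\Omega^\bS)=\sum_{Z\in\mathscr Z}\psi(Y_\bS(Z))\,c(\bS\vee Z)=\sum_{\bS'\supset\bS}a(\bS')\sum_{Z\in\mathscr Z\cap\fs'}\psi(Y_\bS(Z)).$$
For $\bS'\in\mathscr S_\mu$, the inner sum is the sum of a character of $\mathsf s'$. By Lemma \ref{generic}, this character is trivial only if $\mathsf s'=\mathsf s$, that is, only if $\bS'=\bS$. So the right side equals $|\mathsf s|\,a(\bS)$. The proposition is now the identity $c(\{1\})=\sum_\bS a(\bS)$.
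\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\bH$ be a spherical $F$-subgroup of the connected reductive group $\bG$, let $\chi$ be a character of $H$ as in the introduction, and assume Hypothesis \ref{hyp}. For every non-singular elliptic pair $(\bT,\mu)$ and every choice of generic elements $Y_\bS$, the sets $T\bs\Theta_\bS$ are finite, and
$$\dim\Hom_H(\pi(\mu),\chi)=\sum_{\bS\in\mathscr S_\mu}\sgn(\bS)\sum_{\zeta\in T\bs\Theta_\bS}\langle\zeta,\mu\rangle_T^{\chi\varepsilon}.$$
\end{theorem}

\begin{proof}
The finiteness follows from Lemma \ref{regular} and Proposition \ref{count} with $t=1$. If $\mu$ and $\chi$ differ on the central subgroup $\Gamma$, both sides vanish. So we assume that they agree there. Mackey's formula gives
$$\Hom_H(\pi(\mu),\chi)=\prod_{y\in K\bs\Theta}\Hom_{K_y}(\kappa,\chi_y).$$
We compute the dimension of each factor by \eqref{groupdescent} and Proposition \ref{mobius}.

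There are finitely many stabilizers $T_y$, and each $T'_y/\Gamma$ is finite. So only finitely many $t\in T'/\Gamma$ have a fixed point in $\Theta$. For each $t$ and $\bS$, the compactness in Proposition \ref{count} shows that only finitely many $K$-orbits give a nonzero volume. We may therefore regroup the terms according to the $G^{t,\bS}$-orbits $\Xi\subset\Theta^{t,\bS}$, on each of which $\chi_y(t)$ is constant. Proposition \ref{count} then gives
\begin{align*}
\dim\Hom_H(\pi(\mu),\chi)
&=\sum_{\bS\in\mathscr S_\mu}\ \sum_{t\in T'/\Gamma}\ \sum_{y\in T\bs\Theta_\bS^t}\frac{\mu(t)\chi_y(t)^{-1}\eram(t)\sigma(\bG)\sigma(\bG^{t,\bS})}{|T'_y/\Gamma|}\\
&=\sum_{\bS\in\mathscr S_\mu}\sgn(\bS)\sum_{y\in T\bs\Theta_\bS}\ \oint_{T'_y/\Gamma}\mu(t)\,\chi_y(t)^{-1}\,\varepsilon_\bS(t)\,dt.
\end{align*}
By Lemma \ref{character}, the integrand is a character of $T_y$. It is trivial on $T_y\cap T_{0+}$, because $Y_\bS$ and $\lambda_y$ vanish on $\ft_y$. Its average is therefore $\langle Ty,\mu\rangle_T^{\chi\varepsilon}$.
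\end{proof}

\begin{remark}\label{twist}
Let $\bH\to\bT_1$ be an $F$-homomorphism to a torus, and let $\chi_1$ be any character of $T_1$. The graph of the homomorphism is spherical in $\bG\times\bT_1$. Applying the theorem to this subgroup and to $\mu\otimes\chi_1^{-1}$ computes $\dim\Hom_H(\pi(\mu),\chi\chi_1)$. The resulting condition on $p$ does not depend on $\chi_1$.
\end{remark}

\begin{remark}
Condition (2) of Definition \ref{nonsing} was used only to know that $\rho$ is a true representation. Without it, the same formula computes $\sum_{y\in K\bs\Theta}\dim\Hom_{K_y}(\kappa,\chi_y)$ for the virtual representation $\kappa$.
\end{remark}

\begin{corollary}\label{bound}
Under the assumptions of Theorem \ref{main}, $\dim\Hom_H(\pi(\mu),\chi)$ is bounded by a constant that depends only on $(\bG,\bH,V)$ over an algebraic closure of $F$.
\end{corollary}

\begin{proof}
The number of special tori is bounded. For each $\bS$, the number of components $\bM'$ is at most the number of orbits of a Borel subgroup of $\bG^\bS$ on $\bX^\bS$. Comparing \eqref{vj} and \eqref{nbound} with the value of ${\rm v}_0$ gives $\sum[T'_y:C']^{-1}\le|H^1(F,\bC)|$, where the sum is over the $T$-orbits in $\Theta_\bS$ that belong to $\bM'$. By Lemma \ref{slice}, there are at most $2^{\dim\bT}|H^1(F,\bC)|$ such orbits. Finally, $|H^1(F,\bC^\circ)|$ is bounded in terms of $\dim\bT$, and $|H^1(F,\pi_0(\bC))|\le|\pi_0(\bC)|^2$ by the local Euler characteristic formula.
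\end{proof}

We now compare the theorem with \cite{Hak}. Let $\theta$ be an $F$-involution of $\bG$, and let $\bH$ be its full group of fixed points. For $y=gH$, put $\theta_y={\rm Int}(g)\circ\theta\circ{\rm Int}(g)^{-1}$.

\begin{corollary}\label{symm}
If $\bH$ is symmetric and $\chi=1$, then
$$\bigsqcup_{\bS\in\mathscr S_\mu}\Theta_\bS=\{y\in\Theta:\ \theta_y(\bT)=\bT,\ \mu|(T_y\cap T_{0+})=1\}.$$
If $(\bT,\mu)$ is also regular, then every nonzero term in Theorem \ref{main} has sign $+1$, and the theorem reduces to the main theorem of \cite{Hak}.
\end{corollary}

\begin{proof}
If $y\in\Theta_\bS$, then $\theta_y$ fixes $\bS$ and negates $Y_\bS$. So it preserves their common centralizer, which is $\bT$ by Lemma \ref{regular}. Also, $\mu$ is trivial on $T_y\cap T_{0+}$ because $Y_\bS|\ft_y=0$.

Conversely, let $y$ lie in the set on the right, and put $\bD=\bT_y$ and $\bS=\bS(\mathsf d)$. By \eqref{special}, we have $\bS\subset\bD$ and $\fd_0=\fs_0+\fd_{0+}$. Hence $\bS\in\mathscr S_\mu$ and $Y_\bS(\fd_0)\subset\fp$. Lemma \ref{generic} gives $Y_\bS|\fd=0$. So $\theta_y$ negates $Y_\bS$, and $y\in\Theta_\bS$.

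Now let $\mu$ be regular, and suppose that $y\in\Theta_\bS$ gives a nonzero term. The involution $\theta_y$ fixes $x$, preserves $\Psi$ and the numbers $r_\alpha$, and negates the form on $W$. We claim that it fixes no root of $\mathsf G$. The character $\eram|T_0$ is invariant under the rational Weyl group of $(\mathsf G,\mathsf T)$. So $\mu_-\eram$ is in general position, hence non-singular. But the coroot of a fixed root would lie in $\bS$. Then $\mu\eram$ and $\phi$ would both be trivial on its norms, which is a contradiction.

Suppose that $\theta_y$ preserves a symmetric orbit in $\Psi$. It cannot act $\ff_\alpha$-linearly on the corresponding line, since it would then either preserve $\omega$ there or fix a root of $\mathsf G$. So it acts conjugate-linearly. Then $\alpha$ kills $\mathsf s$, and it is a root of $\bG^\bS$. Thus $\theta_y$ permutes the symmetric orbits outside $\bG^\bS$ in pairs. It follows that $\sgn(\bS)=1$, and that for $t\in T'_y$,
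$$\varepsilon_\bS(t)=\big(\eram(t)\sigma^+(\bG)\sigma^+(\bG^t)\big)\cdot\big(\sigma^-(\bG^\bS)\sigma^-(\bG^{t,\bS})\big).$$
The first factor is the sign of $\tr\Weil_W(t)$. Since $W^{\theta_y}$ is Lagrangian, this sign is $\leg\det(t|W^{\theta_y})$, which is the Hakim--Murnaghan character $\varepsilon^+$. The second factor is Lusztig's character, which is the expression for $\varepsilon^-$ used in the proof in \cite{Hak}. Finally, by \cite[\S2.3]{Hak}, exactly ${\rm m}_T^G(\zeta)$ orbits of $T$ in $G/H$ lie above a given $T$-orbit $\zeta$ of involutions. This accounts for the weights in Hakim's formula.
\end{proof}

\begin{example}\label{tunnell}
Let $\bT_1$ be an unramified elliptic torus of ${\rm PGL}_2$, and let $\mu_1,\chi_1$ be depth-zero characters of $T_1$ with $\mu_1^2\ne1$. As in Remark \ref{twist}, take $\bG={\rm PGL}_2\times\bT_1$ with $\bH$ the diagonal copy of $\bT_1$. Then $T=T_1\times T_1$ acts on $\Theta={\rm PGL}_2(F)$ by left and right translation.

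Exactly three of the sets $\Theta_\bS$ are nonempty. For $\bS=\{1\}$ we get one free orbit, with sign $+1$. For $\bS$ the graph of the identity or of inversion we get one coset of $T_1$ in its normalizer, with sign $-1$ and $\varepsilon_\bS=1$. Hence
$$\dim\Hom_{T_1}(\pi(\mu_1),\chi_1)=1-\delta_{\chi_1,\mu_1}-\delta_{\chi_1,\mu_1^{-1}},$$
in agreement with \cite{Tun}.
\end{example}

\begin{thebibliography}{FKS}

\bibitem[AA]{AA} A. Aizenbud and N. Avni, \emph{Bounds on multiplicities of spherical spaces over finite fields}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem[Bri]{Bri} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. \textbf{55} (1986).

\bibitem[CO]{CO} C. Chan and M. Oi, \emph{Characterization of supercuspidal representations and very regular elements}, arXiv:2301.09812.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

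\bibitem[DR1]{DR1} S. DeBacker and M. Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. \textbf{169} (2009).

\bibitem[DR2]{DR2} S. DeBacker and M. Reeder, \emph{On some generic very cuspidal representations}, Compos. Math. \textbf{146} (2010).

\bibitem[DS]{DS} S. DeBacker and L. Spice, \emph{Stability of character sums for positive-depth, supercuspidal representations}, J. Reine Angew. Math. \textbf{742} (2018).

\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha and L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023).

\bibitem[G\'er]{Ger} P. G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977).

\bibitem[GH]{GH} S. Gurevich and R. Hadani, \emph{The geometric Weil representation}, Selecta Math. \textbf{13} (2007).

\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{Symplectic techniques in physics}, Cambridge University Press, 1984.

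\bibitem[Hak]{Hak} J. Hakim, \emph{Distinguished regular supercuspidal representations and inductive constructions of representations}, arXiv:1808.03982.

\bibitem[HM]{HM} J. Hakim and F. Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008).

\bibitem[Ka1]{Kal1} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[Ka2]{Kal2} T. Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.

\bibitem[Kaz]{Kaz} D. Kazhdan, \emph{Proof of Springer's hypothesis}, Israel J. Math. \textbf{28} (1977).

\bibitem[Kne]{Kne} M. Kneser, \emph{Galois-Kohomologie halbeinfacher algebraischer Gruppen \"uber $\mathfrak p$-adischen K\"orpern I, II}, Math. Z. \textbf{88}, \textbf{89} (1965).

\bibitem[Kno]{Kno} F. Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem[Let]{Let} E. Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. \textbf{1859}, Springer, 2005.

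\bibitem[LN]{LN} B. Liu and S. Nie, \emph{Symmetric spaces over a finite ring}, arXiv:2608.17765.

\bibitem[Lus]{Lus} G. Lusztig, \emph{Symmetric spaces over a finite field}, The Grothendieck Festschrift, Vol. III, Birkh\"auser, 1990.

\bibitem[Ree]{Ree} M. Reeder, \emph{On the restriction of Deligne--Lusztig characters}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem[Shi]{Shi} F. Shi, \emph{Twisted periods of Deligne--Lusztig characters on spherical varieties, shifted cotangent bundles, and twisted little Weyl groups}, arXiv:2612.42085.

\bibitem[Spr]{Spr} T. A. Springer, \emph{Trigonometric sums, Green functions of finite groups and representations of Weyl groups}, Invent. Math. \textbf{36} (1976).

\bibitem[Tun]{Tun} J. Tunnell, \emph{Local $\epsilon$-factors and characters of ${\rm GL}(2)$}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).

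\bibitem[Zha]{Zha} C. Zhang, \emph{Distinguished regular supercuspidal representations}, arXiv:1702.04897.

\end{thebibliography}

\end{document}
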